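\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\poly}{\mathop{\mathrm{poly}}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\#SAT in Time $(2-\varepsilon)^n$ for Linear-Size Constant-Depth Circuits\\ with PTF Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that counts, in time $(2-\varepsilon)^n$, the satisfying assignments of a linear-size constant-depth circuit whose gates are constant-degree polynomial threshold functions (PTFs). The weights and fan-ins of the gates are arbitrary.

More precisely, for all constants $k,d$ there is a constant $c$ such that a depth-$d$ circuit of degree-$k$ PTF gates with $s$ wires is handled in time $2^{n-n/\Lambda}$, where $\Lambda=\log^c(4+s/n)$, provided that $\Lambda\le\log n$. A single degree-$k$ PTF is handled in time $2^{(1-\Omega(k^{-8}))n}$.

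Bajpai, Krishan, Kush, Limaye and Srinivasan gave randomized algorithms for these problems that save a small power of $n$ in the exponent. The recent hyperclique algorithms save a constant fraction of $n$, but treat a single polynomial rather than a circuit.

Our main new tool is a way of sharing a short advice string among all gates of small fan-in. Given the advice, each such gate becomes a sum of a few functions, each of which ignores a large block of the variables.
\end{abstract}

\section{Introduction}

In the \#SAT problem for a circuit class, we are given a circuit $C$ on $n$ variables and must count the assignments that it accepts. Exhaustive search takes time $\poly(|C|)\cdot 2^n$. An algorithm has \emph{savings} $S$ if it runs in time $\poly(|C|)\cdot 2^{n-S}$. Two questions arise for any class: whether substantial savings are possible at all, and whether they can be linear in $n$, so that the base of the exponential drops below $2$.

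For constant-depth circuits of polynomial threshold gates with slightly superlinear size, the first question was answered by Bajpai, Krishan, Kush, Limaye and Srinivasan~\cite{BKKLS}. This paper answers the second for circuits of linear size. We begin with the case of one gate.

\begin{definition}[Polynomial threshold functions]
A function $f:\{0,1\}^n\to\{0,1\}$ is a \emph{$k$-PTF} if there is an integer multilinear polynomial $P$ of degree at most $k$ such that $f(x)=1$ exactly when $P(x)\ge0$. The \emph{weight} of $P$ is the largest bit length of a coefficient.\footnote{The paper~\cite{BKKLS} uses $\{-1,1\}$-valued variables and the condition $P<0$. An affine substitution converts one convention to the other and preserves the degree.}
\end{definition}

In the \#SAT problem for $k$-PTFs, the input is such a polynomial, of weight at most $M$. The algorithm of~\cite{BKKLS} for this problem is zero-error randomized and has savings $\tilde\Omega(n^{1/(k+1)})$. We obtain linear savings without randomness.

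\begin{theorem}\label{thm:ptf}
For every constant $k\ge 1$, the \#SAT problem for $k$-PTFs can be solved deterministically in time $\poly(n,M)\cdot 2^{(1-\delta_k)n}$, where $\delta_k=2^{-16}k^{-8}$.
\end{theorem}

Our main result extends this to circuits.

\begin{definition}[$k$-PTF circuits]
In a \emph{$k$-PTF circuit}, every gate computes a $k$-PTF of its inputs and is specified by a polynomial as above. The \emph{size} of the circuit is its number of wires, and its \emph{weight} is the largest weight of a gate. A gate of fan-in $m$ contributes $m$ to the size, although it may have $\Theta(m^k)$ monomials.
\end{definition}

For depth-$d$ circuits of size at most $n^{1+\varepsilon}$, the randomized algorithm of~\cite{BKKLS} has savings $n^{\varepsilon}$, where $\varepsilon>0$ is a small constant depending on $k$ and $d$. We prove the following. All logarithms are to base $2$.

\begin{theorem}\label{thm:main}
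For all constants $k,d\ge1$ there is a constant $c$ with the following property. Let $C$ be a $k$-PTF circuit with $n$ variables, depth $d$, size $s$ and weight $M$. Put $\Lambda=\log^c(4+s/n)$ and suppose that $\Lambda\le\log n$. Then the satisfying assignments of $C$ can be counted deterministically in time
\[\poly(n,M)\cdot 2^{\,n-n/\Lambda}.\]
In particular, if $s=O(n)$, the running time is $\poly(n,M)\cdot(2-\varepsilon)^n$ for a constant $\varepsilon>0$.
\end{theorem}

For size $n\cdot\poly(\log n)$ the savings are $n/\poly(\log\log n)$. They remain at least $n/\log n$ up to size $n\cdot 2^{(\log n)^{\Omega(1)}}$. We in fact prove a more general statement, Theorem~\ref{thm:general}. It also gives linear savings for $k$-PTF circuits of any depth and any number of wires that have at most $\delta n/\log n$ gates, for a constant $\delta>0$ depending on $k$.

\begin{remark}
Theorem~\ref{thm:main} does not reach size $n^{1+\varepsilon}$, and for that size we do not improve on~\cite{BKKLS}. The ideal result would be linear savings throughout their range, which would include CNF formulas of length $n^{1+\varepsilon}$. We have not been able to prove this. Remark~\ref{rem:limit} identifies the step that limits the size.
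\end{remark}

\paragraph{Previous work.}
Impagliazzo, Paturi and Schneider~\cite{IPS} obtained linear savings for satisfiability of depth-two circuits of \emph{linear} threshold gates with $O(n)$ wires. Chen and Santhanam~\cite{CS} improved the dependence on the constant. For larger constant depth, Chen, Santhanam and Srinivasan~\cite{CSS} obtained savings $n^{\Omega(1)}$, and their result was extended to sparse PTF gates in~\cite{KL} and to all $k$-PTF gates in~\cite{BKKLS}. Savings of the form $n^{\Omega(1)}$ are also known for larger circuits with few threshold layers~\cite{Wil14,ACW,LSS}. The bound in Theorem~\ref{thm:main} has the same shape as that of Impagliazzo, Matthews and Paturi~\cite{IMP} for $\mathrm{AC}^0$.

Two developments of 2026 bear directly on our problem. First, the hyperclique hypothesis was refuted by Alman, Li, Pant, Pratt and Williams~\cite{ALPPW} and by Fischer~\cite{Fis}; see also~\cite{CIMY}. This gives linear savings for one degree-$k$ polynomial with small coefficients. The constant in~\cite{ALPPW} is doubly exponentially small in $k$. Fischer also records consequences for weighted hypercliques, by way of~\cite{ABDN}. For fixed $k$, Theorem~\ref{thm:ptf} is a modest step beyond these results: it counts exactly and deterministically for weights of any length.

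Second, the Exponential Time Hypothesis was refuted in preprints of OpenAI and Anthropic; see Gaspers~\cite{Gas} for an account and a generalization. Introducing a variable for each gate, one obtains from~\cite{Gas} a running time of $2^{o(n)}$ for linear-size circuits of any depth in which every gate has fan-in $o(n)$. For those circuits this is far better than our bound. It does not apply once a single dense quadratic gate has fan-in $\Omega(n)$.

To our knowledge, linear savings were not known for circuits that combine the two difficulties, with dense gates of large fan-in sitting above linearly many other gates.

\subsection{Proof outline}

Divide the variables into $t$ large blocks. Say that a function \emph{misses} a block if it does not depend on the variables in it. Both algorithms reduce to counting the zeros of a sum $J_1+\dots+J_t$ in which $J_i$ misses the $i$th block. We solve this problem with savings $\Omega(n/t^8)$.

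\subsubsection*{The algorithm for $k$-PTFs}

If $t>k$, every monomial of degree at most $k$ misses a block, as observed by H{\aa}stad and Goldmann~\cite{HG}. A threshold is a disjoint union of polynomially many exact conditions~\cite{HP}. Reducing such a condition modulo many primes turns it into a long sum of products of $t$ functions, each missing its own block.

We evaluate this sum at all points in nearly linear time. The key step comes from~\cite{ALPPW}: if variables are exchanged in some factors but not in the others, then two factors can come to miss the same variables, and can be merged. We arrange the exchanges so that each round halves the number of factors, at the price of one rectangular matrix product and a constant factor in the parameters. This gives the polynomial dependence on $t$ that the circuit algorithm needs. Rectangular versions of such products are also the subject of~\cite{Rect}, and we claim no priority for the case of fixed $t$.

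\subsubsection*{The algorithm for $k$-PTF circuits}

Suppose that the circuit has linear size, and fix a large constant $F$. There are $O(n/F)$ gates of fan-in greater than $F$. We guess the exact condition that each of them satisfies, using $O(n\log F/F)$ bits in all. Each remaining gate then depends on at most $F^d$ variables, so we could take $t=kF^d+1$. But the savings would then be much smaller than the cost of guessing. We need $t$ to grow more slowly than any power of $F$.

Here is the idea in its simplest form. Suppose that we have many products $L_jR_j$, where $L_j$ misses the blocks in a set $U_j$ and $R_j$ misses all the other blocks. Suppose also that no $U_j$ contains another. If we are told the single number $\beta=\sum_jR_j$, then
\begin{equation}\label{eq:idea}
L_jR_j=\beta L_j-\sum_{j'\ne j}L_jR_{j'},
\end{equation}
and every summand on the right misses a block. The equation defining $\beta$ has the same form, so it can be checked. With $t$ blocks there are $2^{\Omega(t)}$ incomparable sets, and hence one short piece of advice serves exponentially many products. This exponential gain is reminiscent of the multiparty protocols of~\cite{Gro,BGKL}.

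A gate of small fan-in gives rise to products of more than two factors, so we apply \eqref{eq:idea} recursively, halving the number of factors each time. Working through the layers, we reach $t=\poly(\log F)$ with only $O(n/F)$ bits of advice. The savings $n/\poly(\log F)$ then exceed the cost of all the guesses.

\section{Evaluating sums of products}

We work on a random-access machine. Polynomial bounds may depend on the constants $k$ and $d$, and we assume that $n$ exceeds a constant depending on them. We use the following result of Coppersmith; see~\cite{Wil14} for an exposition and for its use in \#SAT algorithms.

\begin{theorem}[\cite{Cop}]\label{thm:cop}
The product of an $N\times D$ matrix and a $D\times N$ matrix, with $D\le N^{0.172}$ and integer entries of $O(\log N)$ bits, can be computed deterministically in time $N^2\poly(\log N)$.
\end{theorem}

\begin{definition}[Block sums and block products]
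Let $\mc B=(B_1,\dots,B_t)$ be a tuple of disjoint sets of variables, called \emph{blocks}.
A \emph{$\mc B$-sum} is an expression $f_1+\dots+f_t$ in which $f_i$ is integer-valued and misses $B_i$.
A \emph{$\mc B$-product} is an expression $f_1\cdots f_t$ in which $f_i$ is $\{0,1\}$-valued and misses $B_i$.
Either one is \emph{explicit} if each $f_i$ is given by a program of size and running time $\poly(n)$.
\end{definition}

Constants are $\mc B$-sums, and so are integer linear combinations of $\mc B$-sums. If every block of $\mc B'$ contains a block of $\mc B$, then every $\mc B'$-sum is a $\mc B$-sum.

When $t=2^\lambda$, we index the blocks by $\F_2^\lambda$. We write $e_1,\dots,e_\lambda$ for its standard basis and $V_\ell$ for the span of $e_1,\dots,e_\ell$.

\begin{theorem}\label{thm:products}
Let $t=2^\lambda\ge2$, let $m\ge1$ be an integer, and let $\mc B$ consist of $t$ blocks of size at least $81t^6m$. Given at most $2^m$ explicit $\mc B$-products, the value of their sum at every point of $\{0,1\}^n$ can be computed deterministically in total time $\poly(n)\cdot2^n$.
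\end{theorem}

\begin{proof}
Put $T=80t^6m$. From each block $B_v$ choose $T$ variables $x_{c,v}$, one for each \emph{column} $c\in[T]$. Call all other variables \emph{spare}.

A \emph{term of order $\ell$} is a product $\prod_{i\in V_\ell}f_i$ of $\{0,1\}$-valued functions, together with a set of \emph{good} columns and an offset $v_c\in\F_2^\lambda$ for each good column $c$. We require that $f_i$ misses $x_{c,v_c+i}$ for all $i\in V_\ell$ and all good $c$. The given products are terms of order $\lambda$ in which every column is good, with offset $0$. Set
\[m_\ell=13^{\lambda-\ell}m,\qquad g_\ell=T/4^{\lambda-\ell}.\]
Since $13\cdot4\le 2^6$, we have $g_\ell\ge80m_\ell$ for all $0\le\ell\le\lambda$.

The procedure $\mc A_1(\ell)$ below receives at most $2^{m_\ell}$ terms $G_j$ of order $\ell$, each with at least $g_\ell$ good columns. They are functions of $n'$ variables, which include all the $x_{c,v}$ and at least $12(m_1+\dots+m_\ell)$ spare variables. The procedure returns the table of $\sum_jG_j$. The initial call has enough spare variables, because $12(m_1+\dots+m_\lambda)\le13^\lambda m\le t^6m$.

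For $A\in\{0,1\}^T$, let $\pi_A$ be the involution on assignments that exchanges the values of $x_{c,v}$ and $x_{c,v+e_\ell}$, for all $v$ and all $c$ with $A_c=1$. If $f$ misses $x_{c,v}$, then $f\circ\pi_A$ misses $x_{c,v+A_ce_\ell}$.

\paragraph{Algorithm $\mc A_1(\ell)$.}
\begin{enumerate}
\item If $\ell=0$, compute the multilinear polynomial of each term and add these polynomials. Evaluate the sum at all points by Yates's algorithm, and return.
\item Keep exactly $g_\ell$ good columns for each term. Find words $A(u,u')\in\{0,1\}^T$, for $u,u'\in\{0,1\}^{6m_\ell}$, such that any two of them differ in at least $g_\ell/4$ good columns of every term.
\item Write the input as $(y,u,u')$, where $u$ and $u'$ each consist of $6m_\ell$ spare variables. Write $G_j=L_jR_j$, where $L_j$ is the product of the factors indexed by $V_{\ell-1}$ and $R_j$ is the product of the others. Define
\[L_{j,u,u'}(y)=L_j(\pi_{A(u,u')}y,u,u'),\qquad R_{j,u,u'}(y)=R_j(\pi_{A(u,u')}y,u,u').\]
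\item With one call to $\mc A_1(\ell-1)$ for each function, compute the tables of
\[E_{j,u'}=\sum_pL_{j,p,u'},\qquad E'_{j,u}=\sum_{p'}R_{j,u,p'},\qquad X_{u,u'}=\sum_j\ \sum_{(p,p')\ne(u,u')}L_{j,p,u'}R_{j,u,p'},\]
where $p$ and $p'$ range over $\{0,1\}^{6m_\ell}$.
\item For each $y$, use one matrix product to compute $Y_{u,u'}(y)=\sum_jE'_{j,u}(y)E_{j,u'}(y)$ for all $u,u'$. Return $Y_{u,u'}(y)-X_{u,u'}(y)$ as the value at $(\pi_{A(u,u')}y,u,u')$.
\end{enumerate}

\paragraph{Correctness.}
The words in Step 2 can be found greedily. Scan $\{0,1\}^T$, and keep a word if it is far enough from all words kept so far. By Hoeffding's inequality, one kept word and one term exclude at most an $e^{-g_\ell/8}\le e^{-10m_\ell}$ fraction of all words. Since $2^{13m_\ell}e^{-10m_\ell}<1$, the scan finds $2^{12m_\ell}$ words.

Next we check that the calls in Step 4 are valid. Each $L_{j,u,u'}$ and each $R_{j,u,u'}$ is a term of order $\ell-1$ with the same good columns as $G_j$; only the offsets change. Now consider a summand $L_{j,p,u'}R_{j,u,p'}$ of $X_{u,u'}$. The pairs $(p,u')$ and $(u,p')$ are distinct. So the words $A=A(p,u')$ and $A'=A(u,p')$ differ in at least $g_{\ell-1}$ good columns of $G_j$. In such a column $c$, the factor of $L_{j,p,u'}$ indexed by $i\in V_{\ell-1}$ misses the variable in position
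\[v_c+i+A_ce_\ell=v_c+(i+e_\ell)+A'_ce_\ell .\]
The factor of $R_{j,u,p'}$ indexed by $i+e_\ell$ misses the same variable. Multiplying these two factors for each $i$ exhibits the summand as a term of order $\ell-1$ with at least $g_{\ell-1}$ good columns. Every call receives at most $2^{13m_\ell}=2^{m_{\ell-1}}$ terms.

Finally, expanding the product in Step 5 gives $Y_{u,u'}-X_{u,u'}=\sum_jL_{j,u,u'}R_{j,u,u'}$, which is the required value.

\paragraph{Running time.}
Every factor that arises is a product of at most $t$ original factors, with some variables fixed and others permuted. It can therefore be evaluated in time $\poly(n)$.

In Step 1, each term misses $g_0\ge m_0$ variables, so its polynomial is found in time $\poly(n)\cdot2^{n'-m_0}$. The whole step takes time $\poly(n)\cdot2^{n'}$. Step 2 and the listing of the terms in Step 4 take time $\poly(n)\cdot2^{T+25m_\ell}$, and $T+25m_\ell\le2T\le n'$. In Step 5 the matrices have outer dimension $N=2^{6m_\ell}$, inner dimension at most $N^{1/6}$, and entries at most $N$. By Theorem~\ref{thm:cop}, this step also takes time $\poly(n)\cdot2^{n'}$.

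There are at most $2^{12m_\ell}+2\cdot2^{7m_\ell}\le2\cdot2^{12m_\ell}$ recursive calls, each on $n'-12m_\ell$ variables. If $\tau_\ell$ bounds the time of a call divided by $2^{n'}$, then $\tau_\ell\le2\tau_{\ell-1}+\poly(n)$. Hence $\tau_\lambda\le t\cdot\poly(n)=\poly(n)$.
\end{proof}

We use the theorem through the following consequence.

\begin{corollary}\label{cor:zeros}
Let $t\ge2$ be a power of two and let $h\ge\log^2n$ be an integer. Let $\mc B$ consist of $t$ blocks of size at least $244t^7h$. The common zeros in $\{0,1\}^n$ of $\poly(n)$ explicit $\mc B$-sums can be counted deterministically in time $\poly(n)\cdot2^{n-h}$.
\end{corollary}

\begin{proof}
Let the sums be $S_0,S_1,\dots$, and let $Q$ be a power of two, of $\poly(n)$ bits, that exceeds all their absolute values. Their common zeros are exactly the zeros of the explicit $\mc B$-sum
\[S=\sum_iQ^iS_i=J_1+\dots+J_t.\]
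Since $|S|\le2^{\poly(n)}$, a nonzero value of $S$ has fewer than $2^h$ prime divisors.

Write the input as $(w,z)$, where $z$ consists of $h$ variables of $B_1$. Let $\mc P$ be the set of the first $4^h$ primes, all of which are at most $8^h$. With brackets denoting indicators, put
\[\Sigma(w)=\sum_z\sum_{p\in\mc P}[\,p\text{ divides }S(w,z)\,]
=\sum_z\sum_{p\in\mc P}\ \sum_{\substack{r\in\mathbb Z_p^t\\ r_1+\dots+r_t=0}}\ \prod_{i=1}^t[J_i(w,z)\equiv r_i \bmod p].\]
Each zero of $S(w,\cdot)$ contributes $4^h$ to $\Sigma(w)$, and all other $z$ together contribute less than $4^h$. So $S(w,\cdot)$ has exactly $\lfloor\Sigma(w)/4^h\rfloor$ zeros.

As a function of $w$, the right side is a sum of at most $2^h4^h8^{h(t-1)}=2^{3ht}$ block products. After removing $z$, the blocks have size at least $243t^7h=81t^6\cdot3ht$. Theorem~\ref{thm:products} therefore computes $\Sigma(w)$ for all $w$ in time $\poly(n)\cdot2^{n-h}$.
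\end{proof}

\section{The algorithm for a single PTF}

We first replace a threshold by equations. To make their number independent of the weight, we use the following theorem.

\begin{theorem}[Frank and Tardos~\cite{FT}]\label{thm:FT}
Given $a\in\mathbb Z^K$, one can find in deterministic polynomial time a vector $\tilde a\in\mathbb Z^K$ with entries of $O(K^3)$ bits such that $\ip ab$ and $\ip{\tilde a}b$ have the same sign (positive, negative or zero) for all $b\in\{0,1\}^K$.
\end{theorem}

A \emph{test} is a pair of equations $Q(y)=0$ and $Q'(y)=0$, where $Q$ and $Q'$ are integer polynomials of degree at most $k$. The next lemma is a version of a decomposition due to Hansen and Podolskii~\cite{HP}.

\begin{lemma}\label{lem:tests}
Given a $k$-PTF $f$ on $m$ variables by a polynomial of weight $M$, one can list in time $\poly(m,M)$ at most $(m+1)^{O(k)}$ tests, each labelled $0$ or $1$ and each of weight $(m+1)^{O(k)}$. Every $y\in\{0,1\}^m$ satisfies exactly one of them, and the label of that test is $f(y)$.
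\end{lemma}

\begin{proof}
Let $P=\sum_\alpha a_\alpha y^\alpha$ represent $f$, where $\alpha$ ranges over the $K\le(m+1)^k$ monomials of degree at most $k$. By Theorem~\ref{thm:FT} we may assume that $|a_\alpha|<2^W$ with $W=O(K^3)$. For $0\le e\le W$ put $P_e=\sum_\alpha\lfloor a_\alpha/2^e\rfloor y^\alpha$. On $\{0,1\}^m$ we have
\[P_0=P,\qquad P_W\le0,\qquad 0\le P_e-2P_{e+1}\le K .\]
Thus the indices $e$ with $P_e(y)\ge0$ form an initial segment of $\{0,\dots,W\}$, which is nonempty exactly when $P(y)\ge0$. If the segment ends at $W$, then $P_W(y)=0$. If it ends at $e<W$, then $P_{e+1}(y)=u$ and $P_e(y)=v$ for some $-K\le u<0\le v\le K$.

Give label $1$ to the test $P_W=0$ (with a trivial second equation) and to all these tests $(e,u,v)$. Exactly one of them holds if $P(y)\ge0$, and none holds otherwise. The same construction applied to $-P-1$ gives the tests with label $0$.
\end{proof}

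We can now prove Theorem~\ref{thm:ptf}. Let $t$ be the least power of two greater than $k$, so that $t\le2k$. Set $h=\lfloor n/(244t^8)\rfloor$.

\paragraph{Algorithm $\mc A$.}
\begin{enumerate}
\item Choose a tuple $\mc B$ of $t$ blocks of size $\lfloor n/t\rfloor$, and list the tests of Lemma~\ref{lem:tests}.
\item For each test with label $1$, count its solutions using Corollary~\ref{cor:zeros}. Output the total.
\end{enumerate}

\paragraph{Correctness.}
A monomial of degree at most $k<t$ misses some block, so both polynomials of a test are explicit $\mc B$-sums. Every satisfying assignment is counted for exactly one test, and no other assignment is counted.

\paragraph{Running time.}
Step 1 takes time $\poly(n,M)$. Step 2 makes $\poly(n)$ calls, each taking time $\poly(n)\cdot2^{n-h}$. Since $244t^8\le2^{16}k^8$, the theorem follows.

\section{Circuits of constant depth}

This section proves Theorem~\ref{thm:main}. We first define what it means to represent functions with the help of advice.

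\begin{definition}[Schemes]
A \emph{$\mc B$-scheme with $r$ advice bits} for functions $g_1,\dots,g_N$ assigns to every $a\in\{0,1\}^r$ two lists of $\mc B$-sums: the \emph{representatives} $g_1^a,\dots,g_N^a$, and some \emph{checks}. The advice $a$ is \emph{accepted at $x$} if all its checks vanish at $x$. We require that for every $x$ exactly one $a$ is accepted, and that $g_j^a(x)=g_j(x)$ for this $a$ and all $j$.

The scheme is \emph{explicit} if both lists can be produced from $a$, as explicit $\mc B$-sums, in time $\poly(n)$.
\end{definition}

The representatives must be $\mc B$-sums for every $a$, but they need be correct only at the points where $a$ is accepted.

Schemes can be combined by concatenating their advice strings and taking the union of their checks. This remains valid when the second scheme depends on the advice of the first, provided that its advice length does not. Indeed, at each $x$ the first checks determine the first string, and then the second checks determine the second string.

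\paragraph{Outline of the procedure.}
Section~\ref{sec:simplify} rewrites gates of small fan-in in terms of simpler gates. Section~\ref{sec:batch} constructs a scheme for a suitably arranged batch of products. Section~\ref{sec:depth} applies it layer by layer. Section~\ref{sec:together} guesses tests for the other gates and invokes Corollary~\ref{cor:zeros}.

\subsection{Simplifying gates of small fan-in}\label{sec:simplify}

An \emph{$F$-modular gate} has at most $F$ Boolean inputs $y_j$ and outputs $\varphi(\sum_jw_jy_j\bmod q)$. Here $2\le q\le F$, the weights $w_j$ are in $\{0,\dots,q-1\}$, and $\varphi:\mathbb Z_q\to\{0,1\}$ is arbitrary. An \emph{$F$-modular formula} is a tree of such gates whose leaves are variables or constants.

\begin{lemma}\label{lem:modular}
Let $F\ge2$. A $k$-PTF of at most $F$ inputs and weight $M$ can be converted in time $\poly(F,M)$ into an $F^{O(k)}$-modular formula of depth $4$.
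\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tests}, the function is an OR of $F^{O(k)}$ tests. The polynomials in these tests take values of absolute value less than $2^W$, for some $W=F^{O(k)}$. Such a value is zero exactly when it is divisible by each of the first $W$ primes. So a test is an AND of $2W$ congruences modulo primes of size $F^{O(k)}$. Each congruence is a modular gate applied to monomials, and each monomial is an AND of at most $k$ inputs. Finally, AND and OR gates of fan-in $m$ are modular gates with $q=m+1$.
\end{proof}

\subsection{Sharing advice within a batch of products}\label{sec:batch}

Fix $t=2^\lambda\ge2$ and an integer $b\ge10$. For $1\le\ell\le\lambda$ put
\[b_\ell=4^{\lambda-\ell}b,\qquad H_\ell=\F_2^{b_\ell},\qquad H=H_1\times\dots\times H_\lambda .\]
Then $|H|\le2^{t^2b}$. Put $T=t^3b$, and let $\mc B$ consist of $Tt$ blocks $B(c,v)$, with $c\in[T]$ and $v\in\F_2^\lambda$.

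We attach to each column $c$ an element $(\xi_{c,1},\dots,\xi_{c,\lambda})\in H$. Call a set $\mc C$ of columns \emph{$\ell$-rich} if for all nonzero $p_1\in H_1,\dots,p_\ell\in H_\ell$ there is a $c\in\mc C$ with
\[\ip{p_1}{\xi_{c,1}}=\dots=\ip{p_\ell}{\xi_{c,\ell}}=1 .\]
In particular, $0$-rich means nonempty.

We can make $[T]$ $\lambda$-rich in time $\poly(|H|)$. Each tuple $(p_1,\dots,p_\lambda)$ of nonzero vectors is served by a $1/t$ fraction of the elements of $H$. So we can greedily choose each column to serve at least a $1/t$ fraction of the tuples not yet served. After $T$ steps at most $|H|e^{-T/t}<1$ tuples remain. Fix such a choice.

For $\phi=(p_1,\dots,p_\ell)\in H_1\times\dots\times H_\ell$, write
\[\phi(c)=\sum_{i\le\ell}\ip{p_i}{\xi_{c,i}}\,e_i\in V_\ell .\]

\begin{definition}[Batches]
A \emph{batch of order $\ell$} is a family of products
\[G_\phi=\prod_{i\in V_\ell}f_{\phi,i}\qquad(\phi\in H_1\times\dots\times H_\ell)\]
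of $\{0,1\}$-valued functions, together with an $\ell$-rich set $\mc C$ and offsets $v_c\in\F_2^\lambda$ for $c\in\mc C$. We require that $f_{\phi,i}$ misses $B(c,v_c+\phi(c)+i)$ for all $\phi$, all $i$ and all $c\in\mc C$.
\end{definition}

\begin{lemma}\label{lem:batch}
Every batch of order $\lambda$ has a $\mc B$-scheme with at most $2^{-b/2}|H|$ advice bits. The advice length depends only on $t$ and $b$. The scheme is explicit if the factors are explicit and $|H|\le\poly(n)$.
\end{lemma}

\begin{proof}
By induction on $\ell$, we construct a scheme with $r_\ell$ advice bits for every batch of order $\ell$. A batch of order $0$ is a single function that misses a block. It is already a $\mc B$-sum, so $r_0=0$.

Let $\ell\ge1$, and write $\phi=(\psi,p)$ with $p\in H_\ell$. Split $G_{\psi,p}=L_{\psi,p}R_{\psi,p}$, where
\[L_{\psi,p}=\prod_{i\in V_{\ell-1}}f_{(\psi,p),i},\qquad R_{\psi,p}=\prod_{i\in V_{\ell-1}}f_{(\psi,p),i+e_\ell}.\]
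The following families, each indexed by $\psi$, are batches of order $\ell-1$.
\begin{itemize}
\item For each $p$, the family $(L_{\psi,p})_\psi$. It uses the set $\mc C$ and the offsets $v_c+\ip p{\xi_{c,\ell}}e_\ell$.
\item For each $p$, the family $(R_{\psi,p})_\psi$. It uses the set $\mc C$ and the offsets $v_c+\ip p{\xi_{c,\ell}}e_\ell+e_\ell$.
\item For each $p\ne p'$, the family $Z_{\psi,p,p'}=L_{\psi,p}R_{\psi,p'}$. It uses the set
\[\mc C'=\{c\in\mc C:\ip{p+p'}{\xi_{c,\ell}}=1\}\]
and the offsets $v_c+\ip p{\xi_{c,\ell}}e_\ell$.
\end{itemize}
To verify the last item, note that $\mc C'$ is $(\ell-1)$-rich because $p+p'\neq0$. For $c\in\mc C'$ and $i\in V_{\ell-1}$, the functions $f_{(\psi,p),i}$ and $f_{(\psi,p'),i+e_\ell}$ both miss the block
\[B\bigl(c,\ v_c+\psi(c)+\ip p{\xi_{c,\ell}}e_\ell+i\bigr).\]
We take their product as the $i$th factor.

Combine the schemes for these $|H_\ell|^2+|H_\ell|$ batches, and denote their representatives by $\hat L$, $\hat R$ and $\hat Z$. For each $\psi$, append to the advice a nonnegative integer $\beta_\psi$ of $b_\ell+1$ bits, and add the check
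\[\sum_p\hat R_{\psi,p}-\beta_\psi .\]
Represent $G_{\psi,p}$ by
\[\hat G_{\psi,p}=\beta_\psi\hat L_{\psi,p}-\sum_{p'\ne p}\hat Z_{\psi,p,p'}.\]
For fixed advice each $\beta_\psi$ is a constant, so the new checks and representatives are $\mc B$-sums.

Fix $x$. The inherited checks accept exactly one value of the inherited advice, and for that value $\hat L,\hat R,\hat Z$ are correct at $x$. The new checks then force $\beta_\psi=\sum_pR_{\psi,p}(x)$, an integer between $0$ and $2^{b_\ell}$. With this value, identity~\eqref{eq:idea} gives $\hat G_{\psi,p}(x)=G_{\psi,p}(x)$. So we have a scheme.

It remains to count the advice. Let $\eta_\ell=r_\ell/(|H_1|\cdots|H_\ell|)$ be the number of bits per product. The construction gives
\[\eta_\ell=(b_\ell+1)2^{-b_\ell}+(2^{b_\ell}+1)\,\eta_{\ell-1}.\]
We claim that $\eta_\ell\le2^{-b_\ell/2}$ for $\ell\ge1$. We have $\eta_{\ell-1}\le2^{-2b_\ell}$, either because $\eta_0=0$ or by induction and $b_{\ell-1}=4b_\ell$. Hence $\eta_\ell\le(b_\ell+3)2^{-b_\ell}\le2^{-b_\ell/2}$, as $b_\ell\ge10$. The case $\ell=\lambda$ is the stated bound.

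The recursion visits $\poly(|H|)$ batches, each with at most $|H|$ members, and forms only integer linear combinations with coefficients of size $\poly(|H|)$. This gives explicitness.
\end{proof}

\subsection{Formulas of larger depth}\label{sec:depth}

\begin{lemma}\label{lem:depth}
For every constant $D\ge0$ there is a constant $c_D$ with the following property. For every integer $F\ge4$ and every $0<\varepsilon\le1$ there is a power of two $t_D=t_D(F,\varepsilon)$ with
\[2\le t_D\le\log^{c_D}(F/\varepsilon)\]
such that the following holds. For every tuple $\mc B$ of $t_D$ blocks, every list of $N$ $F$-modular formulas of depth at most $D$, where $2^{t_D}\le N\le\poly(n)$, has an explicit $\mc B$-scheme with at most $\varepsilon N$ advice bits.
\end{lemma}

\begin{proof}
We use induction on $D$. For $D=0$ take $t_0=2$. A variable or a constant misses one of two disjoint blocks, so no advice is needed.

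Let $D\ge1$, and put $t=t_{D-1}(F,\varepsilon/(4F))=2^\lambda$. Let $b$ be the least power of two with
\[b\ge2\log(4F^t/\varepsilon),\]
so that $b\ge10$. Set $t_D=t^4b$. Then $t_D=O(t^5\log(F/\varepsilon))$. Since $\log(F/\varepsilon)\ge2$, the stated bound on $t_D$ holds for a suitable $c_D$. Arrange the $t_D$ blocks as the blocks $B(c,v)$ of Section~\ref{sec:batch}, with these values of $t$ and $b$.

\paragraph{Assigning blocks to the formulas.}
By adding identity gates and inputs of weight zero, we may assume that each formula has a top gate with exactly $F$ subformulas of depth at most $D-1$. We have $N\ge2^{t^4b}\ge2^t|H|$. Add constant formulas, padded in the same way, until the number $N'$ of formulas is a multiple of $|H|$. Then $N'\le2N$. Divide the formulas into groups of size $|H|$, and give the members of each group distinct \emph{signatures} $\phi\in H$.

For each $\phi$, define a tuple $\mc B^\phi$ of $t$ disjoint blocks by
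\[B_i^\phi=\bigcup_{c\in[T]}B(c,\phi(c)+i)\qquad(i\in\F_2^\lambda).\]
The top gates of the formulas with signature $\phi$ have $FN'/|H|\ge2^t$ subformulas in all. By induction, these subformulas have a $\mc B^\phi$-scheme with at most $\varepsilon/(4F)$ advice bits per subformula. Its checks are also $\mc B$-sums. Combine these schemes over all $\phi$, and call the combined advice $a$. It has at most $\varepsilon N'/4\le\varepsilon N/2$ bits.

\paragraph{Representing the top gates.}
Fix any value of $a$. Consider a formula $g=\varphi(\sum_jw_jy_j\bmod q)$ of signature $\phi$. Substituting the representatives of its subformulas gives
\[\sum_jw_jy_j^a=\sum_{i\in\F_2^\lambda}J_i,\qquad\text{where $J_i$ misses $B_i^\phi$.}\]
For each vector $r=(r_i)_i\in\{0,\dots,F-1\}^t$, put
\[G_{g,r}=\varphi\Bigl(\sum_ir_i\bmod q\Bigr)\cdot\prod_i[\,J_i\bmod q=r_i\,].\]
Wherever $a$ is accepted, $g=\sum_rG_{g,r}$.

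The leading coefficient of $G_{g,r}$ is $0$ or $1$, and we absorb it into one factor. Then $G_{g,r}$ is a product of $t$ Boolean functions, and the $i$th of them misses $B(c,\phi(c)+i)$ for every $c$. This is true for every $a$, whether accepted or not. Hence, for a fixed group and a fixed $r$, the products $G_{g,r}$ form a batch of order $\lambda$, with $\mc C=[T]$ and zero offsets.

Apply Lemma~\ref{lem:batch} to each of these batches, and append the resulting schemes to the one with advice $a$. Represent $g$ by the sum over $r$ of the representatives of the $G_{g,r}$. The number of new advice bits does not depend on $a$, and is at most
\[\frac{N'}{|H|}\cdot F^t\cdot2^{-b/2}|H|\le\frac{\varepsilon N}2 .\]
The total is therefore at most $\varepsilon N$.

Both $|H|$ and $F^t$ are at most $2^{t_D}\le N$. So this layer multiplies the construction and evaluation times by at most $\poly(n)$. As $D$ is constant, the scheme is explicit.
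\end{proof}

\subsection{Putting it together}\label{sec:together}

We prove the following strengthening of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:general}
For all constants $k,d\ge1$ there are constants $c$ and $F_0$ with the following property. Let $F\ge F_0$ be an integer with $\Lambda:=\log^cF\le\log n$. Let $C$ be a $k$-PTF circuit of weight $M$ with at most $Fn$ gates, given together with a set $\mc G$ of gates such that
\begin{enumerate}
\item[(i)] every gate outside $\mc G$ has fan-in at most $F$;
\item[(ii)] every path that avoids $\mc G$ contains at most $d$ gates;
\item[(iii)] $\sum_{g\in\mc G}\log(1+\text{\rm fan-in}(g))\le n/\Lambda$.
\end{enumerate}
Then the satisfying assignments of $C$ can be counted deterministically in time $\poly(n,M)\cdot2^{n-n/\Lambda}$.
\end{theorem}

\begin{proof}
Add the output gate to $\mc G$. This increases the sum in (iii) by at most $O(\log n)$.

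\paragraph{Parameter setting.}
Let $F_1=F^{O(k)}\ge4$ be the bound from Lemma~\ref{lem:modular}. Put
\[t=t_{4d}(F_1,F^{-2}),\qquad\tau=t^k,\qquad h=\lfloor n/(244\tau^8)\rfloor,\qquad N=2Fn .\]
By Lemma~\ref{lem:depth}, we can choose $c\ge2$, depending only on $k$ and $d$, such that $488\tau^8\le\log^{c-1}F$ for all $F\ge4$. Then
\[h\ge(\log F)\cdot n/\Lambda\ge\log^2n,\qquad 2^t\le2^\Lambda\le n\le N\le\poly(n).\]

Let $\mc B$ consist of $\tau$ blocks $B_w$ of size $\lfloor n/\tau\rfloor$, indexed by $w\in[t]^k$. For $1\le\ell\le k$, let $\mc B^{(\ell)}$ be the tuple of $t$ blocks whose $i$th member is $\bigcup_{w:\,w_\ell=i}B_w$.

\paragraph{Algorithm $\mc A^*$.}
List the tests of Lemma~\ref{lem:tests} for every gate in $\mc G$. A \emph{guess} is a choice of one test for each of these gates. For every guess that gives the output gate label $1$, do the following.
\begin{enumerate}
\item Replace the value on every wire leaving a gate of $\mc G$ by the label of its guessed test. By (i), (ii) and Lemma~\ref{lem:modular}, each gate outside $\mc G$ is now computed by an $F_1$-modular formula of depth at most $4d$. List these formulas, the input variables and the two constants, and pad the list to $y_1,\dots,y_N$.
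\item For each $1\le\ell\le k$, construct by Lemma~\ref{lem:depth} a $\mc B^{(\ell)}$-scheme for this list, with at most $N/F^2=2n/F$ advice bits.
\item For every choice of advice for the $k$ schemes, do the following.
\begin{enumerate}
\item Write the representative of $y_j$ in the $\ell$th scheme as $\sum_iJ^{(\ell)}_{j,i}$, where $J^{(\ell)}_{j,i}$ misses the $i$th block of $\mc B^{(\ell)}$.
\item In every guessed test, write each monomial as $y_{j_1}\cdots y_{j_k}$, padding with the constant $1$. Replace it by
\[\prod_{\ell=1}^k\sum_{i}J^{(\ell)}_{j_\ell,i}=\sum_{w\in[t]^k}\ \prod_{\ell=1}^kJ^{(\ell)}_{j_\ell,w_\ell}.\]
\item Using Corollary~\ref{cor:zeros}, count the points that satisfy all the rewritten tests and at which all checks of the $k$ schemes vanish.
\end{enumerate}
\end{enumerate}
Output the sum of all the counts.

\paragraph{Correctness.}
The summand indexed by $w$ in Step 3(b) misses $B_w$. So the rewritten tests are equations between explicit $\mc B$-sums and zero. The checks are also explicit $\mc B$-sums, and there are $\poly(n)$ equations in all. Thus Corollary~\ref{cor:zeros} applies.

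Fix $x$ and a guess. Exactly one choice of advice passes the checks at $x$. For that choice the representatives are correct at $x$. The rewritten tests then say that every guessed test holds, when the inputs of its gate are computed from $x$ and the guessed labels.

Among all guesses, exactly one has this property. To see this, go through $\mc G$ in topological order. If the earlier gates carry their true values, then the inputs of the next gate are correct. By Lemma~\ref{lem:tests}, exactly one of its tests holds, and the label of that test is its true value. This unique guess gives the output gate the label $C(x)$. So $x$ is counted once if $C(x)=1$, and never otherwise.

\paragraph{Running time.}
By Lemma~\ref{lem:tests} and (iii), there are at most $\poly(n)\cdot2^{\kappa n/\Lambda}$ guesses, for a constant $\kappa=O(k)$. Choose $F_0$ so large that every $F\ge F_0$ satisfies
\[F\ge2k\log^cF\qquad\text{and}\qquad\log F\ge\kappa+2 .\]
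The advice then has at most $2kn/F\le n/\Lambda$ bits in all. Each count takes time $\poly(n)\cdot2^{n-h}$. Apart from a factor $\poly(n,M)$, the running time is at most
\[2^{(\kappa+1)n/\Lambda}\cdot2^{\,n-(\log F)n/\Lambda}\le2^{\,n-n/\Lambda}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c'$ and $F_0$ be the constants of Theorem~\ref{thm:general}. Increase $F_0$ so that $F_0\ge4$ and $\sqrt F\ge2\log^{c'+1}F$ for all $F\ge F_0$. Put $\rho=4+s/n$ and $F=\max(F_0,\lceil\rho^2\rceil)$. Let $\mc G$ be the set of gates of fan-in greater than $F$.

After constant gates are removed, the circuit has at most $s\le Fn$ gates. Conditions (i) and (ii) are clear. Since $(\log m)/m$ is decreasing for $m\ge3$,
\[\sum_{g\in\mc G}\log(1+\text{fan-in}(g))\le\frac{2s\log F}{F}\le\frac{2n\log F}{\sqrt F}\le\frac n{\log^{c'}F},\]
which is (iii). Finally, $\log F=O(\log\rho)$ and $\log\rho\ge2$, so $\log^{c'}F\le\log^c\rho$ for a suitable constant $c$. If $\log^c\rho\le\log n$, then Theorem~\ref{thm:general} applies and gives the stated running time.
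\end{proof}

Taking $d=1$, $F=F_0$ and $\mc G$ to be the set of all gates in Theorem~\ref{thm:general} gives the other consequence mentioned in the introduction.

\begin{corollary}
For every constant $k$ there is a $\delta>0$ such that \#SAT for $k$-PTF circuits with at most $\delta n/\log n$ gates, of any depth and weight $M$, can be solved deterministically in time $\poly(n,M)\cdot2^{(1-\delta)n}$.
\end{corollary}

\begin{remark}\label{rem:limit}
The hypothesis $\Lambda\le\log n$ comes from the condition $N\ge2^{t_D}$ in Lemma~\ref{lem:depth}. A batch has $2^{\poly(\log F)}$ members, and the circuit must supply enough gates to fill it. A version of Lemma~\ref{lem:batch} with batches of size $\poly(F)$ would be a natural route to circuits of size $n^{1+\varepsilon}$.
\end{remark}

\end{document}
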